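\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumitem}

\newcommand{\pre}[2]{{}^{#1}#2}
\newcommand{\pow}{\mathscr{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\lPSP}{\ensuremath{\lambda\text{-}\mathrm{PSP}}}
\newcommand{\lh}{\operatorname{lh}}
\newcommand{\ran}{\operatorname{rng}}
\newcommand{\Hull}{\operatorname{Hull}}
\newcommand{\ZFC}{\mathsf{ZFC}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\begin{document}

\title[Representability at singular cardinals]{Representability and perfect subsets\\ at singular cardinals without $\mathsf{I0}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

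\begin{abstract}
Let $\lambda$ be an uncountable strong limit cardinal of countable cofinality. We prove that if there is an extendible cardinal below $\lambda$, then all subsets of $\pre{\omega}{\lambda}$ in $L(\pow(\lambda))$ are TC-representable in the sense of Dimonte and Motto Ros. So are the members of a strictly larger class, the condensing sets, which is closed under complements and relative constructibility.

This comes from a representation theorem with an optimal hypothesis: every condensing set is the projection of a weakly homogeneous tree of size $\lambda^+$ if and only if $\lambda^+$ carries a uniform countably complete ultrafilter. Such an ultrafilter exists whenever $\lambda$ lies above a strongly compact cardinal. It implies that every subset of $\pre{\omega}{\lambda}$ in $L(\pow(\lambda))$ of size greater than $\lambda$ contains a Cantor set, and hence that the Axiom of Choice fails in $L(\pow(\lambda))$. A $\lambda$-supercompact cardinal below $\lambda$ gives the $\lambda$-Perfect Set Property for all condensing sets.
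\end{abstract}

\maketitle

\section{Introduction}

\subsection{Perfect subsets at singular cardinals}

In the classical theory, one route from large cardinals to the Perfect Set Property has two steps. Weakly homogeneously Souslin sets have the property, and large cardinals make all sets of reals in $L(\mathbb{R})$ weakly homogeneously Souslin \cite[Section 32]{Kan}. Dimonte and Motto Ros carried the first step to an uncountable strong limit cardinal $\lambda$ of countable cofinality. They isolated the TC-representable sets and proved the following.

\begin{theorem}[{\cite[Theorem 7.4.12]{DMR}}]\label{thm:DMR}
TC-representable subsets of $\lambda$-Polish spaces have the $\lambda$-Perfect Set Property \textup{(}\lPSP\textup{)}.
\end{theorem}

We are concerned with the second step, which determines how far this theorem reaches. The known results fall into three groups.

\smallskip
(A) The $\lambda$-analytic sets have the \lPSP, and a measurable cardinal above $\lambda$ makes them TC-representable \cite{DMR}. For $\lambda$-coanalytic sets both properties can fail, and the \lPSP{} implies that $0^\dagger$ exists \cite{BDM}. Sets that are $\Sigma_1$-definable from suitably restricted parameters have been treated at limits of measurable cardinals \cite{LM} and under $\mathsf{I2}$ \cite{DIL}.

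\smallskip
(B) Assume $\mathsf{I0}(\lambda)$. After partial results of Woodin \cite{Woo} and Shi \cite{Shi}, Cramer \cite{Cra15} proved the \lPSP{} for all sets in $L(V_{\lambda+1})$. He also announced that, inside that model, all these sets are $\UU(j)$-representable in Woodin's sense \cite[Theorem 84]{Cra17}. They are then TC-representable there \cite[Chapter 8]{DMR}.

\smallskip
(C) Dimonte, Poveda and Thei \cite{DPT} singularize a cardinal which is supercompact up to an inaccessible, and obtain a forcing extension in which all sets in $L(V_{\lambda+1})$ have the \lPSP. Such models are studied further in \cite{ST,PT}.

\smallskip
We show that large cardinals much weaker than $\mathsf{I0}$, placed \emph{below} $\lambda$, give representations outright, and for a class of sets that goes beyond $L(V_{\lambda+1})$. The representation itself needs only compactness.

\subsection{Setup and main results}

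We work in $\ZFC$, and $\lambda$ is always an uncountable strong limit cardinal of countable cofinality. Put $B(\lambda)=\pre{\omega}{\lambda}$. We use the model $L(\pow(\lambda))$, which equals $L(V_{\lambda+1})$ when $\beth_\lambda=\lambda$. Three hypotheses appear, each implying the previous one.
\begin{enumerate}[label=(H\arabic*),leftmargin=3pc]
\item\label{H1} \underline{$\lambda^+$ carries a uniform countably complete ultrafilter.} This holds if some $\kappa<\lambda$ is strongly compact, in which case the ultrafilter can be taken $\kappa$-complete. It also holds if some $\kappa<\lambda$ is merely $\omega_1$-strongly compact.
\item\label{H2} \underline{Some $\kappa<\lambda$ is $\lambda$-supercompact.}
\item\label{H3} \underline{Some $\kappa<\lambda$ is extendible.}
\end{enumerate}

Roughly speaking, a set $A\subseteq B(\lambda)$ \emph{condenses} if, in the transitive collapse of an elementary submodel, the image of $A$ is determined by the images of $H_{\lambda^+}$ and of a parameter (Definition~\ref{def:cond}). A tree is \emph{$\nu$-weakly homogeneous} if $\lambda$-many $\nu$-complete ultrafilters suffice to put a well-founded tower over each point of its projection (Definition~\ref{def:wh}). In contrast to TC-representability, $\nu$ may be smaller than $\lambda$.

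\begin{theorem}\label{thm:main}
For every uncountable cardinal $\nu$, the following are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\lambda^+$ carries a uniform $\nu$-complete ultrafilter;
\item every condensing subset of $B(\lambda)$ is the projection of a $\nu$-weakly homogeneous tree on $\lambda\times\lambda^+$;
\item some subset of $B(\lambda)$ which is not $\lambda$-analytic is the projection of such a tree.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:app}
Suppose that $A\subseteq B(\lambda)$ condenses or belongs to $L(\pow(\lambda))$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Assume that \ref{H1} is witnessed by a $\nu$-complete ultrafilter, $\nu>\omega$. If $|A|>\lambda$, then $\pre{\omega}{\mu}$ injects continuously into $A$ for every cardinal $2\le\mu<\nu$. In particular, $A$ contains a Cantor set.
\item Under \ref{H2}, $A$ has the \lPSP.
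\item Under \ref{H3}, $A$ is TC-representable, and so is every subset of $B(\lambda)$ in $L(A,\pow(\lambda))$.
\end{enumerate}
\end{theorem}

Shelah \cite{She} proved that $L(\pow(\delta))$ satisfies the Axiom of Choice whenever $\delta$ is a singular strong limit cardinal of uncountable cofinality. Above a strongly compact cardinal, the opposite always happens at countable cofinality.

\begin{corollary}\label{cor:AC}
Assume \ref{H1}. Then $L(\pow(\lambda))$ contains no $\lambda^+$-sequence from $B(\lambda)$ which is strictly increasing under eventual domination, and the Axiom of Choice fails in $L(\pow(\lambda))$.
\end{corollary}

Section~\ref{sec:notation} fixes notation. The remaining sections are organized as follows.

\medskip\noindent\textbf{Section~\ref{sec:wh}.} We extend Theorem~\ref{thm:DMR} to ultrafilters of any uncountable completeness, by a derivative argument in the style of Mansfield and Solovay. We then raise completeness by applying an elementary embedding to all the ultrafilters, as Woodin did in the classical theory (see \cite{Lar}).

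\medskip\noindent\textbf{Section~\ref{sec:cond}.} We introduce the condensing sets and compare them with the sets in $L(\pow(\lambda))$.

\medskip\noindent\textbf{Section~\ref{sec:main}.} We prove Theorem~\ref{thm:main}. A branch of our tree interleaves two elementary chains, as in the sandwich arguments of model theory. The ultrafilters are images of Fubini powers of one fine ultrafilter, which we obtain by arguments of Ketonen \cite{Ket} and Solovay \cite{Sol74}. The main point is that only $\lambda$-many different images arise.

\medskip\noindent\textbf{Section~\ref{sec:app}.} We deduce Theorem~\ref{thm:app} and Corollary~\ref{cor:AC}, and say what remains open.

\section{Notation and terminology}\label{sec:notation}

Fix a strictly increasing sequence $(\lambda_n)_{n\in\omega}$ of infinite cardinals cofinal in $\lambda$, and let $C(\lambda)=\prod_n\lambda_n$. Spaces of $\omega$-sequences carry the product of the discrete topologies. We write $H$ for $H_{\lambda^+}$, so that $L(H)=L(\pow(\lambda))$. For an ultrafilter $U$, the expression $\forall^U s\,\varphi(s)$ means that $\{s\mid\varphi(s)\}\in U$. An ultrafilter on $\lambda^+$ is uniform if all its members have size $\lambda^+$.

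A tree $T$ on $\lambda\times K$ is a set of pairs $(v,z)\in\bigcup_n(\pre{n}{\lambda}\times\pre{n}{K})$ closed under restrictions. Put $T(v)=\{z\mid(v,z)\in T\}$. The projection $p[T]$ consists of those $y\in B(\lambda)$ for which some $f\in\pre{\omega}{K}$ satisfies $(y\restriction n,f\restriction n)\in T$ for all $n$. The $\lambda$-analytic subsets of $B(\lambda)$ are the projections of trees with $|K|\le\lambda$.

A \textbf{tower} is a sequence $(\U_n)_{n\in\omega}$ in which $\U_n$ is an ultrafilter on $\pre{n}{K}$ and is the image of $\U_{n+1}$ under restriction. It is \textbf{well-founded} if, whenever $B_n\in\U_n$ for all $n$, some $f\in\pre{\omega}{K}$ satisfies $f\restriction n\in B_n$ for all $n$.

We use two facts from \cite{DMR}. For our purposes they may be taken as the definitions of the \lPSP{} and of TC-representability.

\begin{fact}\label{fct:DMR}
Let $A\subseteq B(\lambda)$.
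\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{\cite[Theorem 3.2.2, Corollary 7.1.3]{DMR}} $A$ has the \lPSP{} if and only if $|A|\le\lambda$ or $C(\lambda)$ injects continuously into $A$.
\item \textup{\cite[Definition 7.4.4, Proposition 7.4.11]{DMR}} Suppose that $\pi$ assigns to each $(v,r)\in\pre{n}{\lambda}\times\pre{n}{\lambda}$ a $\lambda^+$-complete ultrafilter on $\pre{n}{K}$, and that $(\pi(y\restriction n,w\restriction n))_{n\in\omega}$ is a tower for all $y,w\in B(\lambda)$. If $A$ is the set of those $y$ for which some $w$ makes this tower well-founded, then $A$ is TC-representable.
\end{enumerate}
\end{fact}

\section{Weakly homogeneous trees}\label{sec:wh}

\subsection{Definition and basic properties}

\begin{defin}\label{def:wh}
Let $\nu$ be an uncountable cardinal. A tree $T$ on $\lambda\times K$ is \textbf{$\nu$-weakly homogeneous} if there is a set $\UU$ of at most $\lambda$-many $\nu$-complete ultrafilters, each on some $\pre{n}{K}$, with the following property: for every $y\in p[T]$ there is a well-founded tower $(\U_n)_{n\in\omega}$ in $\UU$ such that $T(y\restriction n)\in\U_n$ for all $n$.
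\end{defin}

\begin{proposition}\label{prop:dich}
Let $T$ be $\nu$-weakly homogeneous, and let $(\mu_k)_{k\in\omega}$ be cardinals with $2\le\mu_k<\min\{\nu,\lambda\}$. Then either $|p[T]|\le\lambda$, or $\prod_k\mu_k$ injects continuously into $p[T]$.
\end{proposition}

\begin{proof}
For a subtree $S\subseteq T$, a node $(v,z)\in S$ and $m\ge\lh(v)$, let $W_m(S,v,z)$ be the set of first coordinates of the nodes of $S$ of length $m$ which extend $(v,z)$. Say that $(v,z)$ is \emph{narrow in $S$} if there is $k$ such that $|W_m(S,v,z)|<\mu_k$ for all $m\ge\lh(v)$. Extensions of narrow nodes are narrow, so deleting the narrow nodes leaves a tree. Let $T_0=T$, obtain $T_{\alpha+1}$ by deleting the nodes narrow in $T_\alpha$, and take intersections at limit stages. The sequence stabilizes at some $T_\infty$.

Suppose that $T_\infty\ne\emptyset$. For every $k$, each node of $T_\infty$ has $\mu_k$-many extensions in $T_\infty$ of a common length with pairwise distinct first coordinates. Choosing such extensions recursively gives a continuous injection of $\prod_k\mu_k$ into $p[T]$.

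Suppose now that $T_\infty=\emptyset$. Each $(v,z)\in T$ belongs to $T_\alpha\setminus T_{\alpha+1}$ for a unique $\alpha=\alpha(v,z)$. Let $k(v,z)$ be the least witness to its narrowness in $T_\alpha$, and let
\[
C(v,z)=\{y\in B(\lambda)\mid y\restriction m\in W_m(T_\alpha,v,z)\text{ for all }m\ge\lh(v)\}.
\]
Along a branch $(y,f)$ of $T$, the ordinals $\alpha(y\restriction n,f\restriction n)$ do not increase, so they are eventually constant. Hence
\begin{equation}\label{eq:stab}
y\in C(y\restriction n,f\restriction n)\quad\text{for all large }n.
\end{equation}
For $\U\in\UU$, $v\in\pre{<\omega}{\lambda}$ and $k\in\omega$, let $A_{\U,v,k}$ be the set of all $y$ such that
\[
\{z\in T(v)\mid k(v,z)=k\text{ and }y\in C(v,z)\}\in\U.
\]

These sets cover $p[T]$. Indeed, take $y\in p[T]$ and a tower $(\U_n)_n$ for $y$ as in Definition~\ref{def:wh}. If $y$ is in none of the sets, then by countable completeness $\{z\in T(y\restriction n)\mid y\notin C(y\restriction n,z)\}\in\U_n$ for all $n$. Well-foundedness then yields a branch violating~\eqref{eq:stab}.

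For each $m\ge\lh(v)$, the members of $A_{\U,v,k}$ have fewer than $\mu_k$ restrictions to $m$. Otherwise, pick $\mu_k$-many members with distinct restrictions. As $\mu_k<\nu$, they all lie in a single $C(v,z)$ with $k(v,z)=k$, which contradicts narrowness. Thus $|A_{\U,v,k}|\le\mu_k^\omega<\lambda$, and so $|p[T]|\le\lambda$.
\end{proof}

The padding device in the next proof is taken from \cite[Proposition 8.3.5]{DMR}.

\begin{proposition}\label{prop:TC}
If $T$ is $\lambda^+$-weakly homogeneous and there is a measurable cardinal $\iota>\lambda$, then $p[T]$ is TC-representable.
\end{proposition}

\begin{proof}
We may assume that $T$ is a tree on $\lambda\times K$ with $\iota\subseteq K$, and that $\UU=\{\U^\xi\mid\xi<\lambda\}$. Fix a normal ultrafilter on $\iota$. Let $\V_m$ consist of the subsets of $\pre{m}{K}$ containing all strictly decreasing $m$-sequences from some set of measure one. By Rowbottom's theorem, $(\V_m)_m$ is a tower of $\iota$-complete ultrafilters. For an ultrafilter $\U$ on $\pre{l}{K}$, put $B\in\U{}^\frown\V_m$ if and only if $\forall^{\U}z\,\forall^{\V_m}z'\,(z{}^\frown z'\in B)$.

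Call $(v,r)\in\pre{n}{\lambda}\times\pre{n}{\lambda}$ \emph{legal} if, for each $i<n$, $\U^{r(i)}$ is an ultrafilter on $\pre{i+1}{K}$ which contains $T(v\restriction(i+1))$ and, when $i>0$, projects to $\U^{r(i-1)}$. For a legal pair let $\pi(v,r)=\U^{r(n-1)}$, or the trivial ultrafilter if $n=0$. For an illegal pair, let $l$ be the length of its longest legal restriction, and put $\pi(v,r)=\pi(v\restriction l,r\restriction l){}^\frown\V_{n-l}$.

Each $(y,w)\in B(\lambda)^2$ now determines a tower. If $(y,w)$ has an illegal restriction, this tower is not well-founded, because there is no infinite decreasing sequence of ordinals. If all restrictions are legal and the tower is well-founded, then $y\in p[T]$. Conversely, weak homogeneity provides such a $w$ for each $y\in p[T]$. Now apply Fact~\ref{fct:DMR}(ii).
\end{proof}

\subsection{Raising the completeness}

\begin{lemma}\label{lem:boost}
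Let $\kappa<\lambda$, and let $T$ be $\kappa$-weakly homogeneous.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\kappa$ is $\lambda$-supercompact, then $p[T]$ has the \lPSP.
\item If $\kappa$ is extendible, then $p[T]$ is TC-representable.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\UU$ witness weak homogeneity.

(i) Take an elementary $j\colon V\to M$ with critical point $\kappa$ such that $j(\kappa)>\lambda$ and $\pre{\lambda}{M}\subseteq M$. Then $M$ contains $H$, $j\restriction\lambda$, and an enumeration of $j[\UU]$ of length at most $\lambda$. It therefore contains the tree
\[
T^*=\{(v,z)\mid v\in\pre{<\omega}{\lambda}\text{ and }(j(v),z)\in j(T)\}.
\]
For $y\in B(\lambda)$ we have $j(y)=j\circ y$, so $y\in p[T^*]$ if and only if $j(y)\in p[j(T)]$, if and only if $y\in p[T]$. Let $(\U_n)_n$ be a tower for $y\in p[T]$ as in Definition~\ref{def:wh}. By elementarity, $(j(\U_n))_n=j((\U_n)_n)$ is, in $M$, a well-founded tower of $j(\kappa)$-complete ultrafilters. Moreover $T^*(y\restriction n)=j(T(y\restriction n))\in j(\U_n)$. Hence $T^*$ is $j(\kappa)$-weakly homogeneous in $M$. Apply Proposition~\ref{prop:dich} in $M$ with $\mu_k=\lambda_k$. Both alternatives persist to $V$, since $H\subseteq M$, and Fact~\ref{fct:DMR}(i) applies.

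(ii) Take a limit ordinal $\theta>\lambda$ with $T,\UU\in V_\theta$, and an elementary $j\colon V_\theta\to V_{\theta'}$ with critical point $\kappa$ and $j(\kappa)>\lambda$. The same argument shows that $p[T^*]=p[T]$ and that $T^*$ is $j(\kappa)$-weakly homogeneous in $V_{\theta'}$, and therefore in $V$. Since $j(\kappa)$ is measurable, Proposition~\ref{prop:TC} applies.
\end{proof}

\section{Condensing sets}\label{sec:cond}

\subsection{Definition and examples}

In this section and the next, $\theta$ is a regular cardinal greater than $2^\lambda$. For $X\prec H_\theta$, let $c_X$ be the Mostowski collapsing function of $X$.

\begin{defin}\label{def:cond}
A set $A\subseteq B(\lambda)$ \textbf{condenses} if there are $q\in H$, $\theta$, and $b\in H_\theta$ such that, for all $X,Y\prec H_\theta$ containing $\lambda$, $q$, $b$ and $A$,
\[
c_X(H)=c_Y(H)\ \text{ and }\ c_X(q)=c_Y(q)\quad\Longrightarrow\quad c_X(A)=c_Y(A).
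\]
\end{defin}

The cardinal $\theta$ can be replaced by any sufficiently large $\theta'$, using $(b,H_\theta)$ in place of $b$. The complement of a condensing set condenses. Every subset of $B(\lambda)$ which is definable with parameters over $H$ condenses, and this includes the $\lambda$-projective sets.

Because $\lambda$ has countable cofinality, the collapse of $H$ can be read off from the collapse of $B(\lambda)$.

\begin{lemma}\label{lem:code}
For every $q\in H$ there is $x\subseteq\lambda$ with the following property. If $X,Y\prec H_\theta$ contain $\lambda$, $q$ and $x$, and if $c_X(B(\lambda))=c_Y(B(\lambda))$ and $c_X(x)=c_Y(x)$, then $c_X(H)=c_Y(H)$ and $c_X(q)=c_Y(q)$.
\end{lemma}

\begin{proof}
Let $\langle\cdot,\cdot\rangle$ be G\"odel's pairing function. Say that a set of ordinals $a$ \emph{codes} $r$ if the relation $\{(\xi,\eta)\mid\langle\xi,\eta\rangle\in a\}$ is well-founded and its collapsing function sends $0$ to $r$. The sets coded by subsets of $\lambda$ are exactly the elements of $H$. As $\lambda$ is strong limit, there is a list $(a_\xi)_{\xi<\lambda}$ of subsets of $\lambda$ which includes all the bounded ones and in which $a_0$ codes $q$. Put $x=\{\langle\xi,\eta\rangle\mid\eta\in a_\xi\}$.

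For an $\omega$-sequence $z$ of ordinals, let $g(x,z)$ be the set coded by $\{\eta\mid\exists n\,\langle z(n),\eta\rangle\in x\}$, or $\emptyset$ if there is none. Every subset of $\lambda$ is a countable union of bounded sets, so $H=\{g(x,z)\mid z\in B(\lambda)\}$. Also $q=g(x,\vec0)$, where $\vec 0$ is the constant sequence. The operation $g$ is absolute for transitive models of $\ZFC$ minus Power Set. Hence
\[
c_X(H)=\{g(c_X(x),z)\mid z\in c_X(B(\lambda))\}\quad\text{and}\quad c_X(q)=g(c_X(x),\vec0),
\]
and likewise for $Y$.
\end{proof}

\subsection{Constructibility}

The first result of this subsection needs no large cardinals.

\begin{proposition}\label{prop:least}
Let $\varphi$ be a first-order formula and $q_0\in H$. If some $A\subseteq B(\lambda)$ in $L(\pow(\lambda))$ satisfies $(H,\in,A)\models\varphi[q_0]$, then so does some condensing set.
\end{proposition}

\begin{proof}
Since $\lambda$ is the largest cardinal of $H$, we may include ``$A\subseteq B(\lambda)$'' in $\varphi$. For a transitive set $a$, let $F_a\colon\mathrm{Ord}\times\pre{<\omega}{a}\to L(a)$ be the standard surjection. Its definition from $a$ is absolute for transitive models of $\ZFC$ minus Power Set. Fix $r\in\pre{<\omega}{H}$ such that $F_H(\beta,r)$ satisfies $\varphi[q_0]$ over $H$ for some $\beta$. Take the least such $\beta$, and put $A=F_H(\beta,r)$.

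Let $q=(q_0,r)$, $b=\beta$ and $\theta>\beta$, and let $X\prec H_\theta$ be as in Definition~\ref{def:cond}. By elementarity and absoluteness, $c_X(A)$ is the first set of the form $F_{c_X(H)}(\gamma,c_X(r))$ which is a subset of $c_X(H)$ and satisfies $\varphi[c_X(q_0)]$ over $c_X(H)$. This description involves only $c_X(H)$ and $c_X(q)$.
\end{proof}

We next recall the standard facts about sharps; see \cite{Sol78} and \cite[Section 9]{Kan}. Let $a$ be transitive, with a measurable cardinal above $|a|$. Then $a^\sharp$ exists. It is the set of formulas $\varphi(\vec r,\vec c\,)$, with parameters $\vec r$ from $a$ and a constant for $a$, which hold in $L(a)$ when $\vec c$ is an increasing tuple of Silver indiscernibles. It does not belong to $L(a)$, and it has the following properties.
\begin{enumerate}[label=(S\arabic*),leftmargin=3pc]
\item\label{S1} Every subset of $a$ in $L(a)$ has the form $\{y\in a\mid\varphi(y,\vec r,\vec c\,)\in a^\sharp\}$.
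\item\label{S2} If $a,a^\sharp\in X\prec H_\theta$, then $c_X(a^\sharp)=c_X(a)^\sharp$.
\end{enumerate}
Property~\ref{S2} holds because the sharp is the unique remarkable well-founded blueprint, and the models generated by $c_X(a^\sharp)$ embed into those generated by $a^\sharp$.

\begin{proposition}\label{prop:sharp}
Assume that there is a measurable cardinal above $\lambda$, and let $A$ condense. Then every subset of $B(\lambda)$ in $L(A,\pow(\lambda))$ condenses. Moreover, some condensing set lies outside $L(A,\pow(\lambda))$.
\end{proposition}

\begin{proof}
Let $q,\theta,b$ witness that $A$ condenses. The set $a=H\cup\{A\}$ is transitive, and $L(a)=L(A,\pow(\lambda))$. By~\ref{S1}, a set $Z\subseteq B(\lambda)$ in $L(a)$ has the form $\{y\in B(\lambda)\mid\varphi(y,r,A,\vec c\,)\in a^\sharp\}$ with $r\in H$. Suppose that $X,Y\prec H_\theta$ contain $\lambda,q,r,b,A,a^\sharp$, and that $c_X$ and $c_Y$ agree at $H$ and $(q,r)$. Then they agree at $A$, hence at $a$, hence at $a^\sharp$ by~\ref{S2}, and hence at $Z$. So $Z$ condenses.

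For the last assertion, regard $a^\sharp$ as a subset of $H$ by using a constant symbol for $A$. Take $x$ and $g$ as in the proof of Lemma~\ref{lem:code}. The same argument, with $x$ in place of $r$, shows that $\{z\in B(\lambda)\mid g(x,z)\in a^\sharp\}$ condenses. This set is not in $L(a)$, since $a^\sharp$ is not.
\end{proof}

\section{Which sets are projections of weakly homogeneous trees?}\label{sec:main}

\subsection{A fine ultrafilter}

\begin{lemma}\label{lem:fine}
Suppose that $\lambda^+$ carries a uniform $\nu$-complete ultrafilter, $\nu>\omega$. Then $2^\lambda=\lambda^+$. Moreover, there are an infinite cardinal $\mu<\lambda$ with $\mu^\omega=\mu$ and a $\nu$-complete ultrafilter $U$ on $[\lambda]^{\le\mu}$ such that
\begin{equation}\label{eq:fine}
\forall^U s\,(a\subseteq s)\quad\text{for every }a\in[\lambda]^{\le\mu}.
\end{equation}
\end{lemma}

\begin{proof}
Let $W$ be the given ultrafilter. Write each $\alpha<\lambda^+$ as $\bigcup_n e^\alpha_n$ with $|e^\alpha_n|\le\lambda_n$. By uniformity and countable completeness, for each $\beta<\lambda^+$ there is $n$ such that $\forall^W\alpha\,(\beta\in e^\alpha_n)$. A single $n$ works for all $\beta$ in some set $I$ of size $\lambda^+$. Every countable subset of $I$ is then contained in some $e^\alpha_n$. Therefore
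\[
2^\lambda=\lambda^\omega\le|I|^\omega\le\lambda^+\cdot\lambda_n^\omega=\lambda^+.
\]
Put $\mu=\lambda_n^\omega$ and list $[\lambda]^{\le\mu}$ as $\{a_\beta\mid\beta\in I\}$. Let $U$ be the image of $W$ under $\alpha\mapsto\bigcup\{a_\beta\mid\beta\in I\cap e^\alpha_n\}$.
\end{proof}

\subsection{Interleaved chains}

In this subsection and the next, fix $\nu$, $\mu$ and $U$ as in Lemma~\ref{lem:fine}. Fix also a condensing set $A$ with witnesses $q,\theta,b$, and let $x$ be given by Lemma~\ref{lem:code}. Choose Skolem functions for $H_\theta$. For $\sigma\subseteq B(\lambda)$, let $\Hull(\sigma)$ be the Skolem hull of $\sigma\cup\{\lambda,q,x,b,A\}$.

Call $s\in[\lambda]^{\le\mu}$ \textbf{full} if $\Hull(\pre{\omega}{s})\cap B(\lambda)=\pre{\omega}{s}$. Considering constant sequences, we see that then $\Hull(\pre{\omega}{s})\cap\lambda=s$.

Every $a\in[\lambda]^{\le\mu}$ is contained in a full set. To see this, use $\mu^\omega=\mu$ to build an increasing chain $(a_i)_{i<\omega_1}$ in $[\lambda]^{\le\mu}$ with $a_0=a$ and $\Hull(\pre{\omega}{a_i})\cap B(\lambda)\subseteq\pre{\omega}{a_{i+1}}$. Its union is full. Replacing $U$ by its image under a map which sends each set to a full superset, we may assume that $U$ is an ultrafilter on the collection of full sets. Property~\eqref{eq:fine} is preserved.

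\begin{lemma}\label{lem:sandwich}
Let $(t_k)_{k\ge1}$ and $(u_k)_{k\ge1}$ be $\subseteq$-increasing sequences of full sets. Let $h\colon\bigcup_k t_k\to\lambda$ be strictly increasing, with $\xi\in x\iff h(\xi)\in x$ for all $\xi$ in its domain. Suppose that
\[
h[t_k]\subseteq u_k\subseteq h[t_{k+1}]\quad\text{for all }k\ge1.
\]
Then $h\circ y'\in A$ for every $y'\in A\cap\pre{\omega}{t_1}$.
\end{lemma}

\begin{proof}
The sets $X=\bigcup_k\Hull(\pre{\omega}{t_k})$ and $Y=\bigcup_k\Hull(\pre{\omega}{u_k})$ are elementary submodels of $H_\theta$. By fullness, $X\cap\lambda=\bigcup_k t_k$ and $X\cap B(\lambda)=\bigcup_k\pre{\omega}{t_k}$, and similarly for $Y$. The displayed inclusions therefore have two consequences. First, $h$ is the order isomorphism of $X\cap\lambda$ onto $Y\cap\lambda$, so that $c_Y(h(\xi))=c_X(\xi)$. Second, $z\mapsto h\circ z$ maps $X\cap B(\lambda)$ onto $Y\cap B(\lambda)$.

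For $z\in X\cap B(\lambda)$ we have $c_X(z)=c_X\circ z=c_Y(h\circ z)$. Thus $c_X(B(\lambda))=c_Y(B(\lambda))$. Since $h$ preserves membership in $x$, also $c_X(x)=c_Y(x)$. Lemma~\ref{lem:code} and the choice of $q,\theta,b$ give $c_X(A)=c_Y(A)$. Hence $c_Y(h\circ y')=c_X(y')\in c_Y(A)$, that is, $h\circ y'\in A$.
\end{proof}

Say that full sets $s$ and $s'$ are \textbf{similar} if there is an order isomorphism $\rho\colon s\to s'$ such that:
\begin{itemize}
\item $\xi\in x\iff\rho(\xi)\in x$, and $\xi<\lambda_m\iff\rho(\xi)<\lambda_m$, for all $\xi\in s$ and $m\in\omega$;
\item $z\in A\iff\rho\circ z\in A$, for all $z\in\pre{\omega}{s}$;
\item $t$ is full if and only if $\rho[t]$ is full, for all $t\subseteq s$.
\end{itemize}
The similarity class of $s$ is determined by its order type $\gamma<\mu^+$, countably many subsets of $\gamma$, a subset of $\pre{\omega}{\gamma}$, and a family of subsets of $\gamma$. So there are at most $2^{2^\mu}$ classes. Choose a representative of each class, and let $\rho_s$ be the order isomorphism of $s$ onto the representative of its class.

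\subsection{The representation}

\begin{theorem}\label{thm:rep}
$A$ is the projection of a $\nu$-weakly homogeneous tree on $\lambda\times\lambda^+$.
\end{theorem}

\begin{proof}
We first define the tree. For $n\ge1$, let $N_n$ be the set of all tuples
\[
(y',t_1,\dots,t_n,h,u_1,\dots,u_n)
\]
such that:
\begin{enumerate}[label=(\alph*)]
\item $t_1\subseteq\dots\subseteq t_n$ and $u_1\subseteq\dots\subseteq u_n$ are full, and $y'\in A\cap\pre{\omega}{t_1}$;
\item $h\colon t_n\cap\lambda_n\to\lambda_n$ is strictly increasing, and for all $\xi$ in its domain and all $m\le n$ we have $\xi\in x\iff h(\xi)\in x$ and $\xi<\lambda_m\iff h(\xi)<\lambda_m$;
\item $h[t_k\cap\lambda_n]\subseteq u_k$ for $1\le k\le n$, and $u_k\cap\lambda_n\subseteq h[t_{k+1}\cap\lambda_n]$ for $1\le k<n$.
\end{enumerate}
Such a tuple \emph{lies over} $v\in\pre{n}{\lambda}$ if $h(y'(i))=v(i)$ for all $i<n$ with $y'(i)<\lambda_n$. Its \emph{restriction} to level $m$, for $1\le m\le n$, is
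\[
(y',t_1,\dots,t_m,h\restriction(t_m\cap\lambda_m),u_1,\dots,u_m).
\]
By the last clause of (b), the restriction belongs to $N_m$. It lies over $v\restriction m$ if the original tuple lies over $v$.

Put $K=\bigcup_{n\ge1}N_n$, so that $|K|\le2^\lambda=\lambda^+$. Identify each element of $N_n$ with the sequence of its restrictions to levels $1,\dots,n$, which belongs to $\pre{n}{K}$. Let $T$ consist of the empty pair and of all $(v,z)$ such that $z\in N_{\lh(v)}$ lies over $v$. This is a tree on $\lambda\times K$.

\begin{claim}\label{cl:sound}
$p[T]\subseteq A$.
\end{claim}

\begin{proof}[Proof of the claim]
A branch over $y$ provides a point $y'$, sequences $(t_k)_k$ and $(u_k)_k$, and an increasing sequence of partial functions. Their union $h$ has domain $\bigcup_kt_k$. Letting $n$ tend to infinity in (a)--(c), we obtain the hypotheses of Lemma~\ref{lem:sandwich}. Also $h\circ y'=y$, since every $y'(i)$ is below $\lambda_n$ for large $n$. Hence $y\in A$.
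\end{proof}

We now define the ultrafilters. Let $y\in A$ and $n\ge1$. For full sets with $\ran(y)\subseteq s_1\subseteq\dots\subseteq s_n\subseteq s$, put
\[
\Phi^y_n(s_1,\dots,s_n,s)=\bigl(\rho_s\circ y,\ \rho_s[s_1],\dots,\rho_s[s_n],\ \rho_s^{-1}\restriction(\rho_s[s_n]\cap\lambda_n)\bigr).
\]
On all other tuples of full sets, let $\Phi^y_n$ take the value $\emptyset$. Suppose that
\begin{equation}\label{eq:chain}
\ran(y)\subseteq s_1\subseteq u_1\subseteq s_2\subseteq\dots\subseteq s_n\subseteq u_n\subseteq s,
\end{equation}
where all the sets after $\ran(y)$ are full. Then the concatenated tuple
\[
z^y_n=(\Phi^y_n(s_1,\dots,s_n,s),u_1,\dots,u_n)
\]
belongs to $T(y\restriction n)$. Indeed, (a) and (b) follow from the properties of $\rho_s$. Condition (c) follows from~\eqref{eq:chain}, because $\rho_s^{-1}[\rho_s[s_k]\cap\lambda_n]=s_k\cap\lambda_n$. The tuple lies over $y\restriction n$ since $\rho_s^{-1}\circ\rho_s\circ y=y$.

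For $B\subseteq N_n$, put
\begin{equation}\label{eq:U}
B\in\U^y_n\iff\forall^Us_1\,\forall^Uu_1\cdots\forall^Us_n\,\forall^Uu_n\,\forall^Us\ (z^y_n\in B).
\end{equation}
By~\eqref{eq:fine}, condition~\eqref{eq:chain} holds under this string of quantifiers. Hence $\U^y_n$ is a $\nu$-complete ultrafilter on $N_n$ containing $T(y\restriction n)$. We view it as an ultrafilter on $\pre{n}{K}$, and let $\U^y_0$ be trivial.

\begin{claim}\label{cl:tower}
For every $y\in A$, $(\U^y_n)_{n\in\omega}$ is a well-founded tower.
\end{claim}

\begin{proof}[Proof of the claim]
When~\eqref{eq:chain} holds at level $n+1$, the restriction of $z^y_{n+1}$ to level $n$ is $z^y_n$. The latter does not depend on $s_{n+1}$ and $u_{n+1}$, so the quantifiers on these two variables can be dropped. Thus $\U^y_{n+1}$ projects to $\U^y_n$.

Let $B_n\in\U^y_n$ for $n\ge1$. Choose full sets $s_1\subseteq u_1\subseteq s_2\subseteq\cdots$ containing $\ran(y)$, one at a time, maintaining the following condition. For every $n$, the right side of~\eqref{eq:U} for $B_n$ remains true when the variables chosen so far are given their values and their quantifiers are deleted. Each choice must meet countably many sets in $U$, so the construction can be carried out. At the end, $\forall^Us\,(z^y_n\in B_n)$ holds for every $n$. By countable completeness, a single $s\supseteq\bigcup_ku_k$ works for all $n$. The resulting tuples $z^y_n\in B_n$ are restrictions of one another, as required.
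\end{proof}

Since $T(y\restriction n)\in\U^y_n$, Claims~\ref{cl:sound} and~\ref{cl:tower} give $p[T]=A$. It remains to count the ultrafilters. The sets $u_k$ range over a set of size $\lambda^+$, but they are not arguments of $\Phi^y_n$, and $\Phi^y_n$ has small range.

\begin{claim}\label{cl:count}
For every $n\ge1$, the set $\{\U^y_n\mid y\in A\}$ has size less than $\lambda$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $D$ be the set of all values of the functions $\Phi^y_n$, for $y\in A$. A value other than $\emptyset$ consists of an $\omega$-sequence from a representative, $n$ subsets of that representative, and a partial function from $\lambda_n$ to $\lambda_n$. Hence $|D|\le2^{2^\mu}\cdot2^{\lambda_n}<\lambda$. Let $E_n$ be the set of ultrafilters on $D$. For $k=n,\dots,1$, let $E_{k-1}$ be the set of ultrafilters on $E_k$. As $\lambda$ is strong limit, $|E_0|<\lambda$.

Given $y\in A$, let $\tau^y_n(s_1,\dots,s_n)\in E_n$ be the image of $U$ under the map $s\mapsto\Phi^y_n(s_1,\dots,s_n,s)$. For $k=n,\dots,1$, let $\tau^y_{k-1}(s_1,\dots,s_{k-1})\in E_{k-1}$ be the image of $U$ under $s_k\mapsto\tau^y_k(s_1,\dots,s_k)$. It suffices to show that $\tau^y_0\in E_0$ determines $\U^y_n$.

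Fix $B\subseteq N_n$. Without reference to $y$, define relations $P_k(e,u_1,\dots,u_k)$, for $e\in E_k$, by
\begin{align*}
P_n(e,u_1,\dots,u_n)&\iff\{d\in D\mid(d,u_1,\dots,u_n)\in B\}\in e,\\
P_{k-1}(e,u_1,\dots,u_{k-1})&\iff\{e'\in E_k\mid\forall^Uu_k\,P_k(e',u_1,\dots,u_k)\}\in e.
\end{align*}
By the definition of the image of an ultrafilter, $P_n(\tau^y_n(s_1,\dots,s_n),u_1,\dots,u_n)$ is equivalent to $\forall^Us\,(z^y_n\in B)$. For the same reason,
\begin{multline*}
P_{k-1}(\tau^y_{k-1}(s_1,\dots,s_{k-1}),u_1,\dots,u_{k-1})\\
\iff\forall^Us_k\,\forall^Uu_k\ P_k(\tau^y_k(s_1,\dots,s_k),u_1,\dots,u_k).
\end{multline*}
Combining these equivalences with~\eqref{eq:U}, we find that $B\in\U^y_n$ if and only if $P_0(\tau^y_0)$.
\end{proof}

Thus $\UU=\{\U^y_n\mid y\in A,\ n\in\omega\}$ has size at most $\lambda$, and it witnesses that $T$ is $\nu$-weakly homogeneous. An injection of $K$ into $\lambda^+$ turns $T$ into a tree on $\lambda\times\lambda^+$.
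\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication (1) $\Rightarrow$ (2) is Theorem~\ref{thm:rep}. For (2) $\Rightarrow$ (3), recall that some $\lambda$-coanalytic subset of $B(\lambda)$ is not $\lambda$-analytic \cite[Chapter 5]{DMR}, and that $\lambda$-coanalytic sets condense.

Finally, suppose that (1) fails, and let $\UU$ witness that a tree $T$ on $\lambda\times\lambda^+$ is $\nu$-weakly homogeneous. Each member of $\UU$ must contain a set of size at most $\lambda$. So there is $K_0\subseteq\lambda^+$ with $|K_0|\le\lambda$ such that each member of $\UU$ contains $\pre{n}{K_0}$ for the appropriate $n$. By well-foundedness of the towers, every $y\in p[T]$ has a witness in $\pre{\omega}{K_0}$. Hence $p[T]$ is $\lambda$-analytic, and (3) fails.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Perfect subsets and representability}

\begin{proof}[Proof of Theorem~\ref{thm:app}]
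(i) The completeness of a nonprincipal countably complete ultrafilter on $\lambda^+$ is a measurable cardinal not exceeding $\lambda^+$, so $\nu<\lambda$. For condensing $A$, apply Theorem~\ref{thm:main} and then Proposition~\ref{prop:dich} with $\mu_k=\mu$.

Continuous maps from $\pre{\omega}{\mu}$ to $B(\lambda)$ are coded by elements of $H$. Thus ``$|A|>\lambda$ and $\pre{\omega}{\mu}$ does not inject continuously into $A$'' is first-order over $(H,\in,A)$, with parameter $\mu$. By Proposition~\ref{prop:least}, a counterexample in $L(\pow(\lambda))$ would yield a condensing one.

(ii) Let $j\colon V\to M$ witness that $\kappa<\lambda$ is $\lambda$-supercompact. Then $j[B(\lambda)]=\pre{\omega}{(j[\lambda])}\in M$. Since $B(\lambda)$ maps onto $\lambda^+$, also $j[\lambda^+]\in M$. This set has order type $\lambda^+<j(\lambda^+)$, so it is bounded in $j(\lambda^+)$. The ultrafilter on $\lambda^+$ derived from $j$ and $\sup j[\lambda^+]$ is uniform and $\kappa$-complete. By Theorem~\ref{thm:main} and Lemma~\ref{lem:boost}(i), all condensing sets have the \lPSP. This extends to the sets in $L(\pow(\lambda))$ by Proposition~\ref{prop:least}, as in (i).

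(iii) Let $\kappa<\lambda$ be extendible. Then $\kappa$ is supercompact, so $\lambda^+$ carries a uniform $\kappa$-complete ultrafilter, and there is a proper class of measurable cardinals. By Theorem~\ref{thm:main} and Lemma~\ref{lem:boost}(ii), all condensing sets are TC-representable. Proposition~\ref{prop:sharp}, applied to the empty set, shows that $A$ condenses. A second application shows that all subsets of $B(\lambda)$ in $L(A,\pow(\lambda))$ condense.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AC}]
Write $f<^*g$ if $f(n)<g(n)$ for all large $n$. Suppose that $L(\pow(\lambda))$ contains a $<^*$-increasing sequence of length $\lambda^+$ from $B(\lambda)$. By Theorem~\ref{thm:app}(i), $\pre{\omega}{2}$ injects continuously into its range. The pullback of $<^*$ is then an $F_\sigma$ well-ordering of $\pre{\omega}{2}$. This is impossible, because analytic well-founded relations on Polish spaces have countable rank \cite[Theorem 31.1]{Kec}.

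Any $\lambda$-many elements of $\prod_n\lambda_n^+$ have a $<^*$-upper bound in that product. A well-ordering of $B(\lambda)$ in $L(\pow(\lambda))$ would therefore allow such a sequence to be built there by recursion.
\end{proof}

\subsection{Further remarks}

No property of $H_\lambda$ alone can replace our hypotheses. If $E\subseteq\lambda$ codes $H_\lambda$ and $(\lambda_n)_n$, then $L[E]$ has the same $H_\lambda$ as $V$, and it satisfies both $V=L(\pow(\lambda))$ and the Axiom of Choice.

Three questions are left open.
\begin{enumerate}[label=(\arabic*)]
\item Does \ref{H1}, or a strongly compact $\kappa<\lambda$, give the full \lPSP{} for condensing sets? From a strongly compact $\kappa$ we obtain only copies of $\pre{\omega}{\mu}$ for $\mu<\kappa$. The additional strength of \ref{H2} is used just in Lemma~\ref{lem:boost}(i), which needs $j\restriction\lambda\in M$.
\item The representations in Theorem~\ref{thm:app}(iii) live in $V$, while those obtained from $\mathsf{I0}(\lambda)$ live in $L(V_{\lambda+1})$. Does \ref{H3} also give representations inside $L(\pow(\lambda))$?
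\item Under \ref{H3}, does every TC-representable set condense?
\end{enumerate}

\end{document}
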